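\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\bE{\mathbf E}
\def\bP{\mathbf P}
\def\1{\mathbf 1}
\def\cT{\mathcal T}
\def\eps{\varepsilon}
\def\d{\,\mathrm d}
\def\div{\operatorname{div}}
\allowdisplaybreaks

\begin{document}

\title[SDEs with fractional Sobolev drifts]{SDEs with fractional Sobolev drifts:\\ the sharp threshold for strong solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much of the derivative required in the DiPerna--Lions theory can be replaced by additive Brownian noise. Let $d\ge2$ and $0<s<1$. Strong well-posedness in the class of solutions with bounded densities holds for all divergence-free drifts in $L^q_tW^{s,p}_x$ if and only if $\min\{p,q\}\ge 2/(1+s)$. This threshold is independent of the dimension and lies deep in the supercritical range. The positive part follows from a pathwise uniqueness criterion which holds for every initial condition and needs no assumption on the divergence. We also treat sums of an $L^2$ field and a $BV$ field. The main tool is a bound on the Fisher information of two solutions driven by almost identical noises.
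\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $T>0$ and a Borel vector field $b:[0,T]\times\R^d\to\R^d$, and consider
\begin{equation}\label{SDE}
X_t=X_0+\int_0^t b(r,X_r)\d r+W_t,\qquad 0\le t\le T,
\end{equation}
where $W$ is a standard Brownian motion. Two theories give strong solutions for rough $b$. The first, developed by Krylov--R\"ockner \cite{KR} and R\"ockner--Zhao \cite{RZ}, exploits the noise. It needs no derivative of $b$, but it needs the Ladyzhenskaya--Prodi--Serrin (LPS) condition $b\in L^q_tL^p_x$, $d/p+2/q\le1$. The second, due to DiPerna--Lions \cite{DL} and Ambrosio \cite{Am}, works without noise. It concerns almost every starting point and has no scaling restriction, but it needs one full derivative. This paper answers the question of what happens in between: \emph{once the LPS scaling is abandoned, how many derivatives does the drift need?}

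\subsection{Main results}
A \emph{solution} is a weak solution of \eqref{SDE}, with any initial law, such that $\int_0^T|b(t,X_t)|\d t<\infty$ a.s. It is \emph{strong} if it is adapted to the completed filtration of $(X_0,W)$. Our basic assumption is that, for a Borel function $h:[0,T]\times\R^d\to[1,\infty]$ and all $t,x,y$,
\begin{equation}\label{H}
|b(t,x)-b(t,y)|\le h(t,x)+h(t,y)+\big(h(t,x)^2+h(t,y)^2\big)|x-y|. \tag{H}
\end{equation}

\begin{theorem}\label{Th1}
Let $d\ge1$ and assume \eqref{H}. Consider either of the following classes of solutions:
\begin{enumerate}[(a)]
\item those with $\int_0^T h(t,X_t)^2\d t<\infty$ a.s.;
\item those for which, as $\tau\downarrow0$, both $|\log\tau|^{-1}\int_\tau^T h(t,X_t)^2\d t$ and $\tau^{-c}|X_\tau-X_0|$ tend to zero in probability, for some $c>0$.
\end{enumerate}
Then every solution in the class is strong, and pathwise uniqueness and uniqueness in law hold in the class.

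In particular, suppose that for some $s\in[0,1]$ and some Borel function $G\ge0$,
\begin{equation}\label{Hs}
|b(t,x)-b(t,y)|\le\big(G(t,x)+G(t,y)\big)|x-y|^s .
\end{equation}
Then these conclusions hold for the solutions with $\int_0^TG(t,X_t)^{2/(1+s)}\d t<\infty$ a.s.
\end{theorem}

The last assertion is case (a) with $h=1\vee G^{1/(1+s)}$, since $h^{1+s}r^s\le h+h^2r$.

Call a solution \emph{regular} if $\mathrm{Law}(X_t)\le K\d x$ for some $K<\infty$ and all $t\in[0,T]$. This is the stochastic counterpart of a regular Lagrangian flow.

\begin{theorem}\label{Th2}
Let $d\ge1$, and let $b$ satisfy one of the following conditions:
\begin{enumerate}[(a)]
\item $b\in L^q_tW^{s,p}_x$ with $0<s<1$ and $\min\{p,q\}\ge 2/(1+s)$;
\item $b=b_0+b_1$ with $b_0\in L^2_tL^2_x$, $b_1\in L^1_tBV_x$ and $\div b_1\in L^1_tL^1_x$.
\end{enumerate}
Then regular solutions are strong and pathwise unique. If moreover $(\div b)^-\in L^1_tL^\infty_x$, then a regular solution exists for every initial law with bounded density. It is the limit in probability, uniformly in time, of the solutions with mollified drifts.
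\end{theorem}

\begin{theorem}\label{Th3}
Let $d\ge2$, $0<s<1$ and $p,q\in[1,\infty]$ with $\min\{p,q\}<2/(1+s)$. There is a compactly supported divergence-free $b\in L^q_tW^{s,p}_x$ for which \eqref{SDE} has two regular solutions, with the same $X_0$ and $W$, that differ with probability at least $1/2$.
\end{theorem}

Thus for $1<p<2$ the noise lowers the requirement from one derivative in $L^p$ to exactly $2/p-1$ derivatives, and the endpoint is allowed.

\begin{remark}
\begin{enumerate}[(i)]
\item If $b\in L^q_tC^{2/q-1}_x$ with $1<q<2$, then $G$ in \eqref{Hs} can be taken to depend only on $t$. Pathwise uniqueness is then unconditional. For this critical class, earlier results need an additional Lorentz or Dini condition; see \cite{WWLD}.
\item Case (b) of Theorem \ref{Th1} is designed for critical LPS drifts, with $h=1+|b|$. Indeed, let $d/p+2/q=1$ with $2<q<\infty$, and suppose that the density of $X_t$ is $O(t^{-d/p})$ in $L^{p/(p-2)}$, as it is for Brownian motion. Then H\"older's inequality gives (b).
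\item Luo and Zhao \cite{LZ} found a smooth, compactly supported, divergence-free $B$ such that the drift $t^{-1/2}B(x/\sqrt t)$ admits a weak solution but no strong solution from the origin. Hence $o(|\log\tau|)$ cannot be relaxed to $O(|\log\tau|)$ in Theorem \ref{Th1}(b). It also shows that Theorem \ref{Th2} does not extend to every deterministic starting point.
\item We treat additive noise only, and we make no claim about continuity or weak differentiability in the starting point.
\end{enumerate}
\end{remark}

\subsection{Motivation and previous results}
Zvonkin \cite{Zv} and Veretennikov \cite{Ve} proved strong well-posedness for bounded drifts. The subcritical LPS range is treated in \cite{KR}. At critical scaling, Beck, Flandoli, Gubinelli and Maurelli \cite{BFGM} obtained results for diffuse initial laws, and R\"ockner and Zhao \cite{RZ} constructed strong solutions from every point. Later extensions cover Morrey drifts \cite{Kr} and form-bounded drifts \cite{KM,LZ}. Galeati and Gerencs\'er \cite{GG} covered the subcritical classes $L^q_tC^s_x$ with $q\le2$. Hess-Childs and Rowan \cite{HR} showed that pathwise uniqueness can fail for every negative H\"older exponent.

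All these positive results respect the parabolic scaling. For the space $L^q_tW^{s,p}_x$ this means $d/p+2/q\le1+s$. At the endpoint of Theorem \ref{Th2}(a), by contrast, $d/p+2/q=(1+s)(d+2)/2$. The drift then need not be locally square integrable, so Girsanov's theorem is not available.

Beyond scaling, strong solutions with bounded densities are known for drifts with a full derivative; see \cite{Zh,CJ}, and \cite{Ga} for Leray solutions of the Navier--Stokes equations. With less regularity, the supercritical theory concerns weak solutions \cite{Fi,ZZ,GP} and the advection--diffusion equation \cite{LL,BCC}. We know of no earlier result, for $d\ge2$ and $0<s<1$, that gives strong solvability on a whole supercritical class $L^q_tW^{s,p}_x$ of divergence-free drifts.

The closest negative result is due to Moerschell and Sorella \cite{MS}. They proved non-uniqueness for the advection--diffusion equation with drifts in $L^\infty_tL^p_x$ or $L^p_tL^\infty_x$, $p<2$. Theorem \ref{Th3} follows the same principle: a cascade of the type introduced by Depauw \cite{De} is run faster than diffusion.

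\subsection{Approach and structure}
We drive two solutions $X,Y$ by Brownian motions with correlation $1-\eps^2$. Such perturbations of the noise go back to Tsirelson \cite{Ts}. It suffices to prove that $X_t-Y_t\to0$ as $\eps\to0$. Following Crippa and De Lellis \cite{CDL}, we show that $\log(1+|X_t-Y_t|^2/\eps^2)$ is $o(|\log\eps|)$.

Condition \eqref{H} lets us split $b$ into a part of size $h$ and a part with pointwise Lipschitz constant $h^2$. The second part is harmless in the logarithmic estimate. For the first, we move the finite difference from the drift to the joint density $f$ of $(X_t,Y_t)$. The cost is the square root of the Fisher information of $f$ along the diagonal. Up to truncations, our key estimate is
\[
\int\!\!\int\frac{|(\nabla_x+\nabla_y)f|^2}{f}\d x\d y\d t\le C|\log\eps|,
\]
so this part contributes only about $|\log\eps|^{1/2}$.

Bounding Fisher information by the energy of a drift is classical \cite{Fo}. Its link with the separation of trajectories appears, for smooth equations, in \cite{BBP} and is also used in \cite{LZ}. Here the drift may have infinite energy, and its Lipschitz constant is merely integrable with respect to a law about which nothing is known. We handle the resulting commutator by averaging over the mollification scale (Lemma \ref{LeComm}).

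Section \ref{S2} contains the analytic lemmas, and Section \ref{S3} the criterion for strong solutions. The key estimate is proved in Section \ref{S4} and Theorem \ref{Th1} in Section \ref{S5}. Theorems \ref{Th2} and \ref{Th3} are proved in Section \ref{S6}.

\subsection{Notations}
\begin{itemize}
\item $L^q_tE=L^q([0,T];E)$. The space $W^{s,p}$ is the Sobolev--Slobodeckij space on $\R^d$, and $W^{s,\infty}=C^s$.
\item Points of $\R^{2d}$ are written $\xi=(x,y)$. We put $z=x-y$ and $\nabla^+=\nabla_x+\nabla_y$.
\item $k(\xi)=c\exp(-\sqrt{1+|\xi|^2})$ is a probability density on $\R^{2d}$, and $k_\eta=\eta^{-2d}k(\cdot/\eta)$. For some $C_0\ge1$,
\begin{equation}\label{kernel}
|\nabla k|\le k,\qquad |\nabla^2k|\le Ck,\qquad e^{|\xi|/2}k(\xi)\le C_0k_2(\xi).
\end{equation}
\item Constants $C$ may change from line to line. They never depend on $\eps$, $\eta$ or $\delta$.
\end{itemize}

\section{Analytic preliminaries}\label{S2}

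\subsection{Splitting the drift}
\begin{lemma}\label{LeSplit}
Under \eqref{H}, $b=b_0+b_1$ with universally measurable $b_0,b_1$ satisfying
\[
|b_0|\le Ch,\qquad |b_1(t,x)-b_1(t,y)|\le C\big(h(t,x)^2+h(t,y)^2\big)|x-y| ,
\]
where $C=C(d)$.
\end{lemma}
\begin{proof}
We argue componentwise and suppress $t$. Let $E_j=\{h\le2^j\}$ for $j\ge0$. When $E_j\neq\emptyset$, put
\[
v_j(x)=\inf_{y\in E_j}\{b(y)+2\cdot4^j|x-y|\}.
\]
By \eqref{H}, $b-2^{j+1}\le v_j\le b$ on $E_j$. So $v_j$ is finite and $2\cdot4^j$-Lipschitz. Set $u_j=v_j$ for the first $j$ with $E_j\ne\emptyset$, and afterwards
\[
u_j=\max\big\{v_j-6\cdot2^j,\ \min\{u_{j-1},\,v_j+6\cdot2^j\}\big\}.
\]
Then $u_j$ is $2\cdot4^j$-Lipschitz and $|u_j-b|\le8\cdot2^j$ on $E_j$. On $E_{j-1}$ we have $|u_{j-1}-v_j|\le4\cdot2^j+2\cdot2^j$, so $u_j=u_{j-1}$ there.

Define $b_1=u_j$ on $E_j$, $b_1=0$ on $\{h=\infty\}$, and $b_0=b-b_1$. The two bounds follow by taking the least $j$ such that $E_j$ contains the points involved. Finally, the sets $\{t:E_j\ne\emptyset\}$ and $\{(t,x):v_j<a\}$ are projections of Borel sets, hence universally measurable.
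\end{proof}

Universal measurability is enough, since $b_0$ and $b_1$ will only be integrated against Borel measures.

\subsection{Entropy and Fisher information}
Fix $\delta\in(0,1]$. For $f\ge0$ on $\R^{2d}$ with $\int f\le1$, set
\[
H(f)=\int\Big[(f+\delta)\log\Big(1+\frac f\delta\Big)-f\Big],\quad
I(f)=\int\frac{|\nabla f|^2}{f+\delta},\quad
J(f)=\int\frac{|\nabla^+f|^2}{f+\delta}.
\]
We also use $P(r)=r-\delta\log(1+r/\delta)$, which satisfies
\begin{equation}\label{P}
P'(r)=\frac r{r+\delta},\qquad 0\le P(r)\le\frac{r^2}{r+\delta}.
\end{equation}

\begin{lemma}\label{LeFisher}
Assume $I(f)<\infty$. Let $F:\R^d\to\R^d$ be such that $\|F\|_f^2:=\int(|F(x)|^2+|F(y)|^2)f$ is finite. Then the following hold with $C=C(d)$.
\begin{enumerate}
\item For $R\ge1$, we have $0\le H(f)\le\log(2R/\delta)+CR^{-1/d}I(f)$.
\item $\big|\int F(x)\cdot\nabla_xP(f)+F(y)\cdot\nabla_yP(f)\big|\le C\|F\|_f\,J(f)^{1/2}$.
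\item If $|\Psi(z)|\le(\eps+|z|)^{-1}$, then
\[
\Big|\int\big(F(x)-F(y)\big)\cdot\Psi(x-y)\,f\Big|\le C\|F\|_f\Big(J(f)+\eps^{-2}\int f\wedge\delta\Big)^{1/2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The integrand of $H$ is nonnegative and at most
\[
f\log(1+f/\delta)\le f\log(2R/\delta)+dR^{-1/d}f^{1+1/d}\1_{\{f>R\}}.
\]
The function $w=\sqrt{f+\delta}-\sqrt\delta$ satisfies $\|w\|_2\le1$, and $f\le6w^2$ on $\{f>R\}$. The Gagliardo--Nirenberg inequality in $\R^{2d}$ gives $\int w^{2+2/d}\le C\|\nabla w\|_2^2\le CI(f)$.

(2) We have $|\nabla P(f)|\le\sqrt f\,|\nabla f|/\sqrt{f+\delta}$. So $P(f)\in W^{1,1}$, and $(|F(x)|+|F(y)|)|\nabla P(f)|$ is integrable. By Fubini's theorem, $F(x)\cdot\nabla_yP(f)$ and $F(y)\cdot\nabla_xP(f)$ have integral zero. The integral in question therefore equals $\int(F(x)+F(y))\cdot\nabla^+P(f)$. Now use the Cauchy--Schwarz inequality.

(3) Put $u(x,z)=f(x,x-z)$ and $\tilde u(x,z)=u(x+z,z)$. After a change of variables, the integral equals $\int F(x)\cdot\Psi(z)(u-\tilde u)\d x\d z$. Its square is at most
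\[
\|F\|_f^2\int\frac{(u-\tilde u)^2}{u+\tilde u}\,\frac{\d x\d z}{(\eps+|z|)^2}.
\]
Moreover,
\[
\frac{(u-\tilde u)^2}{u+\tilde u}\le\frac{(u-\tilde u)^2}{u+\tilde u+2\delta}+(u+\tilde u)\wedge2\delta
\le2\big(\sqrt{u+\delta}-\sqrt{\tilde u+\delta}\big)^2+2(u\wedge\delta)+2(\tilde u\wedge\delta).
\]
For a.e. $z$, the function $\tilde u(\cdot,z)$ is a translate of $u(\cdot,z)$ by $z$. Hence
\[
\int\big(\sqrt{u+\delta}-\sqrt{\tilde u+\delta}\big)^2\d x\le|z|^2\int|\nabla_x\sqrt{u+\delta}|^2\d x .
\]
Since $\nabla_xu(x,z)=(\nabla^+f)(x,x-z)$, the claim follows.
\end{proof}

\subsection{A commutator estimate}
Let $(\mu_t)$ be a measurable family of sub-probability measures on $\R^{2d}$, and let $B$ be a vector field in $L^1(\mu_t\d t)$. Put
\[
f_\eta=\mu_t*k_\eta,\qquad \cT_\eta[B](t)=\int\frac{\nabla f_\eta\cdot\big((B\mu_t)*k_\eta\big)}{f_\eta+\delta}.
\]

\begin{lemma}\label{LeComm}
Suppose that $|B(t,\zeta)-B(t,\zeta')|\le(V(t,\zeta)+V(t,\zeta'))|\zeta-\zeta'|$ with $V\ge0$. Then
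\[
\liminf_{\eta\to0}\int|\cT_\eta[B]|\d t\le C(d)\int\!\!\int V\d\mu_t\d t .
\]
\end{lemma}
\begin{proof}
Fix $t$ such that $\mu=\mu_t\neq0$ and $B,V\in L^1(\mu)$, and let $m=(B\mu)*k_\eta$. By \eqref{kernel} and \eqref{P}, $P(f_\eta)m/f_\eta\in W^{1,1}$. Integrating by parts,
\[
|\cT_\eta[B]|=\Big|\int P(f_\eta)\div\frac m{f_\eta}\Big|\le\int\frac{|f_\eta\div m-m\cdot\nabla f_\eta|}{f_\eta+\delta}.
\]
At the point $\xi$, the expression in the numerator equals
\[
\iint\nabla k_\eta(\xi-\zeta)\cdot\big(B(\zeta)-B(\zeta')\big)\,k_\eta(\xi-\zeta')\,\mu(\mathrm d\zeta)\mu(\mathrm d\zeta').
\]
Let $\ell_\eta(\xi)=\eta^{-1}|\xi|k_\eta(\xi)$. Since $|\zeta-\zeta'|\le|\xi-\zeta|+|\xi-\zeta'|$, its absolute value is at most
\[
2f_\eta\,\big((V\mu)*\ell_\eta\big)+2(\mu*\ell_\eta)\big((V\mu)*k_\eta\big).
\]
To bound $\mu*\ell_\eta$, introduce the doubling ratio
\[
A_\eta=C_0\,\frac{f_{2\eta}+\delta}{f_\eta+\delta}\ge1 .
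\]
Apply the inequality $a\le\log A+e^a/A$ with $a=|\xi-\zeta|/(2\eta)$ and $A=A_\eta(\xi)$. By \eqref{kernel},
\[
\mu*\ell_\eta\le2f_\eta\log A_\eta+2C_0f_{2\eta}/A_\eta\le2(f_\eta+\delta)(1+\log A_\eta).
\]
Also $|\nabla\log A_\eta|\le2/\eta$, so $(\log A_\eta)*k_\eta\le\log A_\eta+C$. Altogether,
\[
|\cT_\eta[B]|\le C\int V\,(1+\log A_\eta)\d\mu .
\]
Along dyadic scales the logarithms telescope. At every point,
\[
\sum_{j=1}^n\log A_{2^{-j}}\le n\log C_0+\log(1+\|k\|_\infty/\delta).
\]
Integrate in $t$, average over $\eta=2^{-1},\dots,2^{-n}$, and let $n\to\infty$.
\end{proof}

\section{A criterion for strong solutions}\label{S3}

Let $(X^i,W^i)$, $i=1,2$, be solutions with the same initial law. They may be defined on different spaces, and they may also be the same solution. Let $Q^i(x,w;\cdot)$ be the conditional law of $X^i$ given $(X^i_0,W^i)=(x,w)$.

For $0<\eps<1/3$, take standard Brownian motions $W$ and $\widetilde W$ and a variable $X_0$ with the given initial law, all independent. Put
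\[
W'=\varrho W+\sqrt{1-\varrho^2}\,\widetilde W,\qquad \varrho=1-\eps^2 .
\]
Given $(X_0,W,W')$, draw $X$ and $Y$ independently with laws $Q^1(X_0,W;\cdot)$ and $Q^2(X_0,W';\cdot)$. We call this the \emph{$\eps$-coupling}.

The increments of $W^i$ after time $t$ are independent of the past of $(X^i,W^i)$. Hence the restriction of $Q^i(x,w;\cdot)$ to paths on $[0,t]$ depends only on $x$ and $w|_{[0,t]}$, up to null sets. As in the proof of the Yamada--Watanabe theorem \cite[Chapter IV, \S1]{IW}, it follows that $(W,\widetilde W)$ remains a Brownian motion in the joint filtration. In that filtration, $(X,W)$ and $(Y,W')$ solve \eqref{SDE}.

\begin{lemma}\label{LeCrit}
Suppose that, for each $t\in(0,T]$, the $\eps$-coupling satisfies $X_t-Y_t\to0$ in probability as $\eps\to0$. Then both solutions are strong, and they are given by the same measurable function of the initial value and the noise.
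\end{lemma}
\begin{proof}
Let $\psi:\R^d\to\R^d$ be bounded, Lipschitz and injective. Put $F_i(x,w)=\int\psi(\gamma_t)\,Q^i(x,w;\mathrm d\gamma)$. By conditional independence,
\[
\bE|\psi(X_t)-\psi(Y_t)|^2=\sum_{i=1}^2\bE|\psi(X^i_t)-F_i(X^i_0,W^i)|^2+\bE|F_1(X_0,W)-F_2(X_0,W')|^2 .
\]
The left side tends to zero. The sum does not depend on $\eps$, so it vanishes. Thus $X^i_t$ is a function of $X_0^i$ and $W^i|_{[0,t]}$.

Approximating $F_2$ in $L^2$ by bounded continuous functions shows that $F_2(X_0,W')\to F_2(X_0,W)$ in $L^2$. Hence $F_1=F_2$ a.e. Continuity of the paths finishes the proof.
\end{proof}

\section{Estimates for the coupled solutions}\label{S4}

Consider an $\eps$-coupling, and write
\[
\Xi=(X,Y),\qquad Z=X-Y,\qquad L=\log(1/\eps),\qquad \delta=\eps^{6d+2}.
\]
Let $b=b_0+b_1$, and let $g\ge1+|b|+|b_0|^2$ be a Borel function. Set
\[
B_i(t,\xi)=(b_i(t,x),b_i(t,y)),\qquad V(t,\xi)=g(t,x)+g(t,y).
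\]
Fix $t_0\in[0,T)$ with $\int_{t_0}^TV(t,\Xi_t)\d t<\infty$ a.s., and fix $\Lambda\in[1,L]$. For $t\ge t_0$ we localize with the decreasing weight
\[
M_t=\1_{\{|X_{t_0}|\le1/\eps,\ |Z_{t_0}|\le\eps\}}\exp\Big(-\frac1\Lambda\int_{t_0}^tV(r,\Xi_r)\d r\Big),
\qquad \mu_t(\cdot)=\bE\big[M_t\1_{\{\Xi_t\in\,\cdot\}}\big].
\]
Since $MV\d t=-\Lambda\d M$,
\begin{equation}\label{budget}
\int_{t_0}^T\!\!\int V\d\mu_t\d t\le\Lambda .
\end{equation}
As $M$ decreases, \eqref{SDE} and \eqref{budget} give $\int|\xi|\d\mu_t\le C/\eps$. If $\mu_t$ has a density $f_t$, then splitting at $|\xi|=\eps^{-3}$ yields
\begin{equation}\label{tail}
\int f_t\wedge\delta\le C\delta\eps^{-6d}+C\eps^2\le C\eps^2 .
\end{equation}
Throughout this section we assume that
\begin{equation}\label{C}
\liminf_{\eta\to0}\int_{t_0}^T|\cT_\eta[B_1]|\d t\le C_1\Lambda .
\end{equation}
The constants below depend only on $d$, $T$ and $C_1$.

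\begin{proposition}\label{PropKey}
For a.e. $t\in(t_0,T)$, the measure $\mu_t$ has a density $f_t$ with $I(f_t)<\infty$. Moreover, with $\chi(t)=1\wedge\eps^{-2}(t-t_0)$,
\[
\int_{t_0}^T\chi(t)J(f_t)\d t\le CL .
\]
\end{proposition}
\begin{proof}
\emph{Step 1: the entropy inequality.} The covariance matrix $a$ of $(W_1,W_1')$ satisfies $a\xi\cdot\xi=\varrho|x+y|^2+\eps^2|\xi|^2$. It\^o's formula for $M_tk_\eta(\xi-\Xi_t)$ gives
\[
\partial_tf_\eta=\tfrac12\div(a\nabla f_\eta)-\div\big(((B_0+B_1)\mu_t)*k_\eta\big)-\Lambda^{-1}(V\mu_t)*k_\eta .
\]
By \eqref{kernel} and \eqref{budget}, every term is integrable in $(t,\xi)$. Multiply by $\log(1+f_\eta/\delta)$, which is nonnegative, bounded and Lipschitz in $\xi$. We obtain
\[
\frac{\mathrm d}{\mathrm dt}H(f_\eta)+\frac14J(f_\eta)+\frac{\eps^2}2I(f_\eta)\le\cT_\eta[B_0]+\cT_\eta[B_1].
\]
For $t_0<t<t_0+\eps^2$, use Lemma \ref{LeFisher}(1) with $R^{1/d}=C'\eps^{-2}(t-t_0)^{-1}$ and $C'$ large. This gives
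\[
\chi'H(f_\eta)\le\chi'\log(2R/\delta)+\tfrac14\eps^2\chi I(f_\eta),\qquad \int\chi'\log(2R/\delta)\d t\le CL .
\]
Now multiply the differential inequality by $\chi$ and integrate. Along a sequence $\eta\to0$ provided by \eqref{C},
\begin{equation}\label{entropy}
\frac14\int_{t_0}^T\chi\big(J(f_\eta)+\eps^2I(f_\eta)\big)\d t\le CL+\int_{t_0}^T\chi\,\cT_\eta[B_0]\d t .
\end{equation}

\emph{Step 2: existence of a density.} By the Cauchy--Schwarz inequality,
\begin{equation}\label{dom}
\frac{|(B_0\mu_t)*k_\eta|^2}{f_\eta+\delta}\le(|B_0|^2\mu_t)*k_\eta .
\end{equation}
Hence $|\cT_\eta[B_0]|^2\le I(f_\eta)\int V\d\mu_t$. Since $I(f_\eta)\le\eta^{-2}$ is finite, we may absorb this term in \eqref{entropy}. It follows that $\int\chi I(f_\eta)\d t$ is bounded along our sequence, for fixed $\eps$.

By Fatou's lemma and Rellich's theorem, for a.e. $t$ a subsequence of $\sqrt{f_\eta+\delta}$ converges in $L^2_{loc}$. So $\mu_t$ has a density $f_t$. Then $f_\eta\to f$ in $L^1(\mathrm dt\d\xi)$, and $\nabla\sqrt{f_\eta+\delta}\to\nabla\sqrt{f+\delta}$ weakly in $L^2(\chi\d t\d\xi)$. In particular $I(f_t)<\infty$ for a.e. $t$.

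\emph{Step 3: the logarithmic bound.} The right side of \eqref{dom} now converges in $L^1(\mathrm dt\d\xi)$. By generalized dominated convergence,
\[
\frac{(B_0f)*k_\eta}{\sqrt{f_\eta+\delta}}\to\frac{B_0f}{\sqrt{f+\delta}}\quad\text{strongly in }L^2(\mathrm dt\d\xi).
\]
Thus the last term in \eqref{entropy} converges to $\int\chi\int B_0\cdot\nabla P(f)\d\xi\d t$. Lower semicontinuity, Lemma \ref{LeFisher}(2) and \eqref{budget} give
\[
\int_{t_0}^T\chi J(f_t)\d t\le CL+C\Lambda^{1/2}\Big(\int_{t_0}^T\chi J(f_t)\d t\Big)^{1/2}.
\]
The left side is finite by Step 2, and $\Lambda\le L$. The proposition follows.
\end{proof}

\begin{lemma}\label{LeRough}
If $|F(t,x)|^2\le g(t,x)$ and $|\Psi(z)|\le(\eps+|z|)^{-1}$, then
\[
\int_{t_0}^T\Big|\int\big(F(t,x)-F(t,y)\big)\cdot\Psi(x-y)\d\mu_t\Big|\d t\le C\sqrt{\Lambda L}.
\]
\end{lemma}
\begin{proof}
By \eqref{budget}, the times $t\le t_0+\eps^2$ contribute at most $C\eps^{-1}(\eps^2\Lambda)^{1/2}$. For the remaining times, combine Lemma \ref{LeFisher}(3) with \eqref{budget}, \eqref{tail} and Proposition \ref{PropKey}.
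\end{proof}

\section{Proof of the uniqueness criterion}\label{S5}

Let $\phi(z)=\log(1+|z|^2/\eps^2)$. Then
\begin{equation}\label{phi}
|\nabla\phi(z)|\le\frac3{\eps+|z|},\qquad|\nabla^2\phi|\le C\eps^{-2}.
\end{equation}
Since $\phi\ge L$ on $\{|z|\ge\sqrt\eps\}$, we also have, for $t\ge t_0$,
\begin{equation}\label{cheb}
\bP(|Z_t|\ge\sqrt\eps)\le\bP(M_T<1/2)+2L^{-1}\bE[M_t\phi(Z_t)].
\end{equation}

\begin{proof}[Proof of Theorem \ref{Th1}]
Take two solutions in the same class with the same initial law, and form their $\eps$-coupling. Split $b$ by Lemma \ref{LeSplit}, and let $g=C(|b|+h^2)$ with $C=C(d)$ large. Lemma \ref{LeComm} and \eqref{budget} give \eqref{C} with $C_1=C_1(d)$.

In case (a) let $t_0=0$. In case (b) let $t_0=\eps^{1/c}$, where $c$ is the smaller of the two exponents. The laws of $X$ and of $Y$ do not depend on $\eps$. So in both cases $\bP(M_{t_0}=1)\to1$ and
\[
L^{-1}\int_{t_0}^TV(t,\Xi_t)\d t\to0\quad\text{in probability}.
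\]
We can therefore choose deterministic $\Lambda=\Lambda(\eps)\ge1$ with $\Lambda/L\to0$ so slowly that $M_T\to1$ in probability.

The quadratic variation of each component of $W-W'$ is $2\eps^2t$. Apply It\^o's formula to $M_t\phi(Z_t)$ and discard the nonpositive term $\phi(Z)\d M$. By \eqref{phi},
\[
\bE[M_t\phi(Z_t)]\le C+\int_{t_0}^t\!\!\int\big(b(r,x)-b(r,y)\big)\cdot\nabla\phi(x-y)\d\mu_r\d r .
\]
The part of the integrand coming from $b_1$ is at most $CV$, so it contributes at most $C\Lambda$. By Lemma \ref{LeRough}, $b_0$ contributes at most $C\sqrt{\Lambda L}$. Hence $\bE[M_t\phi(Z_t)]=o(L)$, and \eqref{cheb} shows that $Z_t\to0$ in probability for each $t>0$. All the assertions now follow from Lemma \ref{LeCrit}.
\end{proof}

\section{Application to Sobolev and \texorpdfstring{$BV$}{BV} drifts}\label{S6}

We start with a standard compactness argument; compare \cite{Fi}.

\begin{lemma}\label{LeComp}
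Let $b^n\to b$ and $\tilde b^n\to b$ in $L^1([0,T]\times B_R)$ for every $R$. Let $X^n,\tilde X^n$ be strong solutions for these drifts with the same $X_0$ and $W$, whose densities are bounded by a fixed $K$. Suppose that $b^n(t,X^n_t)$ and $\tilde b^n(t,\tilde X^n_t)$ are uniformly integrable for $\mathrm dt\otimes\bP$. Then a subsequence of $(X^n,\tilde X^n,W)$ converges in law to a pair of regular solutions of \eqref{SDE} with a common initial value and a common noise.
\end{lemma}
\begin{proof}
Uniform integrability gives tightness. The density bound passes to the limit. So does the independence of the future increments of $W$ from the past of the triple.

For a bounded continuous field $c$, the functional
\[
\Gamma_c(\gamma,w)=1\wedge\sup_{t\le T}\Big|\gamma_t-\gamma_0-\int_0^tc(r,\gamma_r)\d r-w_t\Big|
\]
is continuous, and
\[
\bE\Gamma_c(X^n,W)\le\bP(\sup_t|X^n_t|\ge R)+K\|b^n-c\|_{L^1([0,T]\times B_R)}.
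\]
Pass to the limit and replace $c$ by $b$, using the density bound again. The limit $X$ satisfies
\[
\bE\Gamma_b(X,W)\le2\bP(\sup_t|X_t|\ge R)+2K\|b-c\|_{L^1([0,T]\times B_R)}.
\]
Let $c\to b$ and then $R\to\infty$. The same argument applies to $\tilde X^n$.
\end{proof}

\subsection{Well-posedness}
\begin{proof}[Proof of Theorem \ref{Th2}]
{\bf Uniqueness in case (a).} We use a pointwise inequality of Haj{\l}asz type \cite{Ha}. Let
\[
G(t,x)=2^{d+1}\sup_{r>0}r^{-s}\fint_{B_r(x)}|b(t,w)-b(t,x)|\d w .
\]
Averaging $|b(x)-b(y)|\le|b(w)-b(x)|+|b(w)-b(y)|$ over $w\in B_{|x-y|}(x)$ gives \eqref{Hs}. For $p<\infty$, Jensen's inequality gives
\[
G(t,x)^p\le C\int\frac{|b(t,w)-b(t,x)|^p}{|w-x|^{d+sp}}\d w .
\]
So $G\in L^q_tL^p_x$, and this is also clear for $p=\infty$. Put $\rho=2/(1+s)\le p\wedge q$. Every regular solution satisfies
\[
\bE\int_0^TG(t,X_t)^\rho\d t\le C\int_0^T\|G(t)\|_p^\rho\d t<\infty,
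\]
so Theorem \ref{Th1} applies.

\smallskip
{\bf Uniqueness in case (b).} Couple two regular solutions with the same initial law and density bound $K$. In Section \ref{S4} take $g=1+|b|+|b_0|^2$, $t_0=0$ and $\Lambda=\sqrt L$. Then $M_T\to1$ in probability.

\emph{Step 1: verification of \eqref{C}.} Write $(B_1\mu_t)*k_\eta=f_\eta B_1+R_\eta$. Both marginals of $\mu_t$ are bounded by $K\d x$, so
\[
\|R_\eta\|_1\le\iint k_\eta(w)|B_1(\zeta)-B_1(\zeta+w)|\,\mu_t(\mathrm d\zeta)\d w\le CK\eta\|b_1(t)\|_{BV}.
\]
Using $|\nabla f_\eta|\le f_\eta/\eta$ and $P(f_\eta)\le f_\eta$, we get
\[
|\cT_\eta[B_1]|\le\Big|\int P(f_\eta)\div B_1\Big|+\eta^{-1}\|R_\eta\|_1\le CK\|b_1(t)\|_{BV}.
\]

\emph{Step 2: anisotropic norms.} This step adapts the idea of \cite{Am}. Let $\sigma$ be the total variation measure of the singular part of $\nabla b_1$ on $(0,T)\times\R^d$, and write that part as $N\sigma$. Alberti's theorem \cite{Al} states that the polar matrix of the singular derivative of a $BV$ field has rank one almost everywhere. Since $\div b_1\in L^1$, we have $N=e\otimes e'$ with $e\perp e'$, $\sigma$-a.e.

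Conjugation by a matrix in $SL_d$ that contracts $e$ and dilates $e'$ makes such an $N$ as small as we wish. By compactness, finitely many matrices suffice for a given accuracy. Fix $\kappa>0$. Approximating the corresponding Borel partition in $L^1(\sigma)$, we find $A_1,\dots,A_n\in SL_d$ and a smooth partition of unity $\psi_i(t,x)$ with bounded derivatives such that
\[
\sum_i\int\psi_i|A_iNA_i^{-1}|\d\sigma<\kappa .
\]
Truncate the absolutely continuous part of $\nabla b_1$ at a high level. This gives finite measures $\nu_i=\nu_i(t,\mathrm dx)\d t$ with
\begin{equation}\label{nu}
|A_i\nabla b_1A_i^{-1}|\le C_\kappa\d x\d t+\nu_i,\qquad\sum_i\int\psi_i\d\nu_i\le\kappa .
\end{equation}
Here and below, $C_\kappa$ may depend on $\kappa$ and $C$ may not.

\emph{Step 3: the logarithmic estimate.} Apply It\^o's formula to $M_t\sum_i\psi_i(t,X_t)\phi(A_iZ_t)$. We have $\sum_i\psi_i=1$ and $|\phi(A_iz)-\phi(z)|\le C_\kappa$. The covariation of $X$ and $Z$ is $\eps^2t$ times the identity. So the terms containing derivatives of $\psi_i$, and the second order terms, contribute at most $C_\kappa\Lambda$. Thus
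\[
\bE[M_t\phi(Z_t)]\le C_\kappa\Lambda+\sum_i\int_0^t\!\!\int\psi_i(r,x)\,A_i\big(b(r,x)-b(r,y)\big)\cdot(\nabla\phi)(A_iz)\d\mu_r\d r .
\]
For $b_0$, apply Lemma \ref{LeRough} with $F=\psi_ib_0$. The remaining error in the integrand is at most $C_\kappa|b_0(y)|$. Hence $b_0$ contributes at most $C_\kappa\sqrt{\Lambda L}$.

For $b_1$, we may restrict to $|A_iz|\le1$ and replace $\psi_i(x)$ by $\psi_i(x)\wedge\psi_i(y)$, at a cost of $C_\kappa\Lambda$. Recall that for $u\in BV$ and $x,y$ outside a null set,
\[
|u(x)-u(y)|\le C\sum_{x'\in\{x,y\}}\int_{|w-x'|\le2|x-y|}|w-x'|^{1-d}\,|\nabla u|(\mathrm dw).
\]
As in \cite{CJ}, we divide this by $\eps+|x-y|$. Taking $u=A_ib_1\circ A_i^{-1}$ and using \eqref{nu}, we obtain for $|A_iz|\le1$
\[
\frac{|A_i(b_1(x)-b_1(y))|}{\eps+|A_iz|}\le C_\kappa+C(\Theta_i*\nu_i)(x)+C(\Theta_i*\nu_i)(y),
\quad
\Theta_i(w)=\frac{\1_{\{|A_iw|\le2\}}}{|A_iw|^{d-1}(\eps+|A_iw|)}.
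\]
Since $\det A_i=1$, we have $\int\Theta_i\le CL$. Also $\int|w|\Theta_i\le C_\kappa$. The marginal bounds therefore show that $b_1$ contributes at most
\[
C_\kappa\Lambda+CK\sum_i\iint\psi_i\,(\Theta_i*\nu_i)\d x\d r\le C_\kappa\Lambda+CK\kappa L .
\]
Hence $\limsup_{\eps\to0}L^{-1}\bE[M_t\phi(Z_t)]\le CK\kappa$ for every $\kappa>0$. We conclude by \eqref{cheb} and Lemma \ref{LeCrit}.

\smallskip
{\bf Existence and convergence.} Let $b^n$ be spatial mollifications of $b$, and let $X^n$ be the corresponding solutions. The Jacobian of their flows is at least $\exp(-\|(\div b)^-\|_{L^1_tL^\infty_x})$. So the densities of $X^n_t$ are uniformly bounded.

In case (a), $b^n(t,X^n_t)$ is bounded in $L^\rho(\mathrm dt\otimes\bP)$, where $\rho>1$. In case (b), it is uniformly integrable because $b^n$ converges in $L^1+L^2$. Lemma \ref{LeComp} gives a regular solution.

Now apply that lemma to any two subsequences of $(X^n)$. By pathwise uniqueness, each limit pair lies on the diagonal. So $(X^n)$ is Cauchy in probability, as in \cite{GK}, and its limit is the regular solution.
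\end{proof}

\subsection{Sharpness}
The building block exchanges two squares.

\begin{lemma}\label{LeBlock}
Let $D\subset\R^2$ be the union of two adjacent unit squares, with centre $x_D$, and let $0<\alpha<1/4$. There is a divergence-free field $v$, vanishing outside $D$ and with $|v|\le C$, such that:
\begin{enumerate}
\item $v$ and its flow maps $\varphi_t$, $0\le t\le1$, are $C/\alpha$-Lipschitz;
\item $\varphi_1(x)=2x_D-x$ whenever $\operatorname{dist}(x,D^c)\ge\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
After an affine change of variables, $D=[-1,1]^2$. Take an even integer $j\in[2/\alpha,4/\alpha]$ and let $\|x\|=(x_1^j+x_2^j)^{1/j}$. Then $\|x\|\le1-\alpha/2$ on $[-1+\alpha,1-\alpha]^2$.

The field $w=\frac12\nabla^\perp\|x\|^2$ is odd, $1$-homogeneous and $Cj$-Lipschitz. Let $\gamma$ be its orbit on $\{\|x\|=1\}$. Euler's identity gives $\det(\gamma,\dot\gamma)=1$. So $\gamma(\theta+a)=-\gamma(\theta)$, where $a\le4$ is the enclosed area.

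Put $v=a\beta(\|x\|)w$, where $\beta$ is smooth, $\beta=1$ on $[0,1-\alpha/2]$, $\beta=0$ on $[1,\infty)$, and $|\beta'|\le C/\alpha$. Then
\[
\varphi_t(r\gamma(\theta))=r\gamma(\theta+ta\beta(r)).
\]
In the frames $(\gamma,\dot\gamma)$, the differential of $\varphi_t$ is a shear with entry $tar\beta'(r)$. These frames are bounded uniformly in $j$ and have determinant one, which gives (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th3}]
First let $d=2$. Fix a large integer $m$ and put $N=m^2+1$. Let $\alpha_k=\alpha_0(k+1)^{-2}$. The small numbers $\alpha_0$ and $\tau$ will be chosen in Step 3.

\emph{Step 1: the drift.} Divide $[0,1]^2$ into the usual squares of side $m^{-k}$, which form generation $k$. Label the grandchildren of a square by pairs $(i,j)$, meaning the $j$th child of the $i$th child. Consider the permutations
\[
\pi(i,j)=(j,i),\qquad \pi'(i,j)=(i+1\bmod m^2,\,j).
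\]
Each is a product of $S=S(m)$ factors, every factor being the identity or a transposition of adjacent grandchildren.

To a square $Q$ of generation $k$ we assign a time interval $I_Q$ of length $\tau N^{-k}$, starting from $[0,\tau)$. Divide $I_Q$ into $N$ equal slots. We use one of two schedules:
\begin{itemize}
\item \emph{serial}: the interval of the $i$th child is the $i$th slot;
\item \emph{parallel}: the interval of every child is the first slot.
\end{itemize}
Divide the last slot into $S$ equal steps. During them we carry out the factors of $\pi$ in $Q$, using rescaled copies of Lemma \ref{LeBlock} with $\alpha=\alpha_k$.

Let $b$ be the sum of all these fields, and let $b^n$ be the sum over generations $k<n$. Define $\tilde b^n$ by adding to $b^n$ the fields of generation $n$, built from $\pi'$ in place of $\pi$. The fields $b^n$ and $\tilde b^n$ are bounded, divergence-free and Lipschitz in $x$.

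\emph{Step 2: regularity.} At each time at most one generation $k$ is active. Then $|b|\le C(N/m)^k$ and $|\nabla b|\le C(k+1)^2N^k$. By interpolation,
\[
\|b(t)\|_{W^{s,p}}\le C(k+1)^2(Nm^{s-1})^k\,|\operatorname{supp}b(t)|^{1/p}.
\]
Suppose $p<2/(1+s)$, and use the serial schedule. Then $|\operatorname{supp}b(t)|\le m^{-2k}$, and $N<m^{1-s+2/p}$ for large $m$. So $b\in L^\infty_tW^{s,p}_x$.

Suppose instead $q<2/(1+s)$, and use the parallel schedule. Generation $k$ is active for a time $\tau N^{-k-1}$, and $N^{q-1}<m^{(1-s)q}$ for large $m$. So $b\in L^q_tW^{s,p}_x$.

In both schedules, generation $k$ occupies a space-time set of measure at most $N^{-k}$. Its $L^{3/2}_{t,x}$ norm is therefore at most $C(N/m^3)^{k/3}$. Hence $b^n\to b$ and $\tilde b^n\to b$ in $L^{3/2}_{t,x}$.

\emph{Step 3: a good event.} Let $X_0$ be uniform on $[0,1]^2$. Let $X^n,\tilde X^n$ solve \eqref{SDE} with drifts $b^n,\tilde b^n$ and the same $X_0,W$. Their densities are at most one. The \emph{checkpoints} of $Q$ are the left endpoint of $I_Q$ and the $S+1$ endpoints of its steps. Choose $\theta<1/2$ with $N^\theta>m$. Consider the event on which:
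\begin{itemize}
\item $|W_t-W_{t'}|\le K|t-t'|^\theta$ for all $t,t'\in[0,T]$;
\item for every $Q$ of generation $k\le n$, at each checkpoint of $Q$, neither solution lies in $Q$ within distance $\alpha_km^{-k-2}$ of the boundary of a grandchild.
\end{itemize}
The second condition fails with probability at most $8(S+2)\sum_k\alpha_k$. Choose $K$ and $\alpha_0$, independently of $n$ and $\tau$, so that the event has probability at least $1/2$. Since $N^\theta>m$, for any $C$ we can then choose $\tau<T$ so small that
\begin{equation}\label{margin}
C\alpha_k^{-2}K(\tau N^{1-k})^\theta<\alpha_km^{-k-2}\qquad\text{for all }k\ge0 .
\end{equation}
On the good event, the following hold for every $Q$ of generation $k\le n$.
\begin{enumerate}[(i)]
\item A solution which lies in a grandchild of $Q$ at a checkpoint of $Q$ stays there for a further time $\tau N^{1-k}$, as long as its drift vanishes on that grandchild.
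\item During a step of $Q$ in which a transposition is carried out, a solution in $Q$ moves from its grandchild to the image of that grandchild.
\end{enumerate}
Property (i) follows at once from \eqref{margin}. For (ii), let $[t_1,t_2]$ be the step, with field $v$ and flow $\varphi$. If $X$ is the solution, put $\gamma_t=X_t-W_t+W_{t_1}$. Estimating the variation of $t\mapsto\varphi_{t_2-t}(\gamma_t)$ by Lemma \ref{LeBlock}(1), we find
\[
|\gamma_{t_2}-\varphi_{t_2-t_1}(X_{t_1})|\le\frac C{\alpha_k}\int_{t_1}^{t_2}|v(X_t)-v(\gamma_t)|\d t\le C\alpha_k^{-2}K(t_2-t_1)^\theta .
\]
By Lemma \ref{LeBlock}(2), the point $\varphi_{t_2-t_1}(X_{t_1})$ lies in the image grandchild, at distance at least $\alpha_km^{-k-2}$ from its boundary. So \eqref{margin} gives (ii).

\emph{Step 4: separation.} We claim the following on the good event. If $Q$ has generation $k\le n$, and the two solutions coincide and lie in $Q$ at the start of $I_Q$, then they lie in different children of $Q$ at its end.

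For $k=n$, the solution $X^n$ stays in its grandchild by (i), while $\tilde X^n$ is moved by $\pi'$ according to (i) and (ii). This proves the claim in that case.

Let $k<n$, and assume the claim for generation $k+1$. Suppose the solutions start in the $i$th child $Q'$. By (i) they stay in $Q'$, and coincide, until $I_{Q'}$ begins. At the end of $I_{Q'}$ they lie in grandchildren $(i,j)$ and $(i,j')$ of $Q$ with $j\ne j'$. By (i), applied to $Q'$, they remain there until the last slot of $I_Q$. By (ii) they end in $(j,i)$ and $(j',i)$, which proves the claim.

Taking $Q=[0,1]^2$ gives
\[
\bP\big(|X^n_\tau-\tilde X^n_\tau|\ge\alpha_0m^{-2}\big)\ge1/2\qquad\text{for all }n.
\]
By Step 2, Lemma \ref{LeComp} applies. The event above is closed, so the same inequality holds for the limiting pair of regular solutions.

For $d>2$, write $x=(x',x'')\in\R^2\times\R^{d-2}$ and take $X_0$ uniform on $[0,1]^d$. Replace each planar field $u$ by $\beta(x'')(u(t,x'),0)$, where $\beta\in C_c^\infty$ equals one on a large ball. The new fields are divergence-free and obey the bounds of Step 2. Under the H\"older bound on $W$, the last $d-2$ coordinates stay in that ball. The first two coordinates then solve the planar equation, and the argument is unchanged.
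\end{proof}

\end{document}
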